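\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}

\numberwithin{equation}{section}

\title
[Condition $(\Psi)$ and analytic symbols]
{Wave packets and $L^2$ solvability for pdo's with analytic symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

The object of this article is the evolution equation
\begin{equation}
(D_t + a^w(t,x,D)+ib^w(t,x,D)) u = f \quad \text{in } [0,1]\times\RR^n .
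\label{cp}
\end{equation}
The symbols $a$ and $b$ are real and smooth in $X=(x,\xi)$, with all $X$
derivatives continuous in $(t,X)$. Our concern is the case in which $b$ has
the same strength as $a$. Microlocally, every pseudodifferential equation of
principal type has this form.

We view solutions through the Bargmann transform
\[
Tu(x,\xi)=2^{-\frac n2}\pi^{-\frac{3n}4}\int e^{-\frac12(x-y)^2}e^{i\xi(x-y)}u(y)\,dy ,
\]
an isometry of $L^2(\RR^n)$ into $L^2(\RR^{2n})$. We write $H_a=(a_\xi,-a_x)$
for the Hamilton field of $a$ and $X^t=\chi(t,0)X$ for its trajectories, and
we set
\[
q(t,X)=b(t,X^t).
\]

If $b=0$ and the derivatives of $a$ of order two and higher are bounded, then
$Tu$ is essentially transported by this flow, see \cite{T}, \cite{KT}.
Marzuola, Metcalfe and Tataru \cite{MMT} allow a term $b$ whose derivatives of
order \emph{one} and higher are integrable along the flow. Then \eqref{cp} is
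still a small perturbation of the ordinary differential equations
$\dot v=qv+f$ on the individual rays.

If $b$ is as large as $a$ this is no longer so, and one would like to know
whether conditions on single rays still control the evolution. The natural
condition is
\begin{equation}
q(t_0,X)>0,\quad t>t_0\quad\Longrightarrow\quad q(t,X)\ge0 .
\label{psi}
\end{equation}
For the equation on a ray it gives
$\sup|v|\le|v(0)|+|v(1)|+\int|f|\,dt$, however large $q$ is. Whether the same
bound holds in $L^2$ for \eqref{cp} is the question behind the local
solvability problem of Nirenberg and Treves \cite{NT}.

We recall the terminology. Let $P$ be a properly supported classical
pseudodifferential operator of order $m$ in an open subset of $\RR^d$, with
principal symbol $p(z,\zeta)$. It is of \emph{principal type} if
$\p_\zeta p\ne0$ wherever $p=0$ and $\zeta\neq0$. It satisfies
\emph{condition $(\Psi)$} if, for homogeneous $e$, the function $\Im(ep)$
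never changes sign from $-$ to $+$ along an oriented null bicharacteristic of
$\Re(ep)$ on which $e\neq0$. Thus \eqref{psi} is condition $(\Psi)$ for the
adjoint of \eqref{cp}. Condition $(P)$ excludes sign changes in both
directions; for differential operators it is the same as $(\Psi)$. Finally,
$P$ is solvable at $z_0$ with a \emph{loss of $\mu$ derivatives} if for each
$s\in\RR$ there is a neighborhood of $z_0$ in which $Pu=f$ can be solved with
$u\in H^{s+m-\mu}_{loc}$ for every $f\in H^s$. The example $P=D_1$ shows that
$\mu=1$ is the best one can hope for in general.

By a theorem of Moyer and H\"ormander, $(\Psi)$ is necessary for local
solvability \cite[Section 26.4]{H}. The main published results on sufficiency
are as follows.

\begin{thm}\cite{NT}, \cite{BF}, \cite{L1}, \cite{L2}, \cite{D}, \cite{L4}
Let $P$ be of principal type and satisfy condition $(\Psi)$.

a) If $P$ satisfies condition $(P)$, or if $d=2$, then $P$ is solvable with a
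loss of one derivative.

b) In general $P$ need not be solvable with a loss of one derivative.

c) $P$ is always solvable with a loss of $3/2$ derivatives.
\label{old}
\end{thm}

Nirenberg and Treves proved (a) for differential operators with analytic
principal part. Beals and Fefferman removed the analyticity, and the case
$d=2$ is due to Lerner. The counterexample (b) is also Lerner's. Dencker
proved that $(\Psi)$ is sufficient for solvability, and Lerner brought the
loss down to the value in (c).

The example in (b) is built from flat functions. Among the open problems in
\cite{L3}, Lerner asks which condition must be added to $(\Psi)$ in order to
recover the loss of one derivative, and he singles out the case of analytic
principal symbols. For analytic operators Tr\'epreau \cite{Tr} obtained
microlocal solvability in hyperfunctions, which gives no Sobolev bound. Our
main result is that the theorem of Nirenberg and Treves, with its optimal
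estimate, holds for all pseudodifferential operators with analytic principal
symbol.

\begin{thm}
Let $P$ be of principal type and satisfy condition $(\Psi)$. If its principal
symbol is real analytic for $\zeta\ne0$, then $P$ is solvable at every point
with a loss of one derivative.
\label{maint}
\end{thm}

No analyticity is required of the lower order terms. The theorem follows from
an estimate for \eqref{cp} in the symbol class of \cite{T}, \cite{KT}, with
bounds that are only integrable in time. Let $\gamma$ be a positive continuous
function on $[0,1]$, and assume that
\begin{equation}
|\p_X^\alpha a|+|\p_X^\alpha b|\le c_\alpha\gamma(t)\quad(|\alpha|\ge2),
\qquad \|\nabla_X^2q\|\le\gamma(t).
\label{sym}
\end{equation}
Write $q_t=q(t,\cdot)$. The condition which we add to \eqref{psi} is that, for
some $N\ge2$ and $C_0$, and for all $t_0$ and $t$,
\begin{equation}
|H_{q_{t_0}}^Nq_t|\le C_0\sum_{j=0}^{N-1}\gamma(t_0)^{N-j}|H_{q_{t_0}}^jq_t|
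\qquad\text{on }\{q_{t_0}=0\}.
\label{F}
\end{equation}

\begin{thm}
Assume \eqref{psi}, \eqref{sym} and \eqref{F}, and suppose that
$\kappa=\int_0^1\gamma\,dt$ is sufficiently small.

a) If $u\in C^1([0,1];\mathcal S(\RR^n))$ solves \eqref{cp}, then
\begin{equation}
\|u\|_{L^\infty L^2}\le\big\|\sup_t|Tu(t,X^t)|\big\|_{L^2_X}
\lesssim\|u(0)\|_{L^2}+\|u(1)\|_{L^2}+\|f\|_{L^1L^2}.
\label{est}
\end{equation}

b) For each $f\in L^1L^2$ the equation $(D_t+a^w-ib^w)u=f$ has a solution in
$(0,1)\times\RR^n$ with $\|u\|_{L^\infty L^2}\lesssim\|f\|_{L^1L^2}$.

The constants and the bound on $\kappa$ depend only on $n$, $N$, $C_0$ and
finitely many $c_\alpha$.
\label{evol}
\end{thm}

For analytic symbols \eqref{F} always holds locally, because the ring of
convergent power series is Noetherian. It also holds in both cases of
Theorem~\ref{old}(a). Under $(P)$, $q_t$ vanishes near each regular zero of
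$q_{t_0}$ on the zero set of $q_{t_0}$, so the left side of \eqref{F} is zero.
If $n=1$ and $q=\beta(t,x)|\xi|$, then the left side is $O(|q_t|)$.

For operators in evolution form we can say exactly how much regularity is
needed. Let $(M_k)$ be a logarithmically convex sequence with $M_0=M_1=1$ and
$\sup_k(M_{k+1}/M_k)^{1/k}<\infty$. The Denjoy--Carleman class $\cQ$ consists
of the functions which locally satisfy
$|\p^\alpha f|\le C^{|\alpha|+1}\alpha!\,M_{|\alpha|}$. It is
\emph{quasianalytic} if its germs are determined by their Taylor series. The
analytic class is $M_k=1$.

\begin{thm}
Let $n\ge2$. Consider real symbols $a,b$ on
$\RR^{1+n}\times(\RR^n\setminus0)$ which are homogeneous of degree one in
$\xi$ and have bounded derivatives on $|\xi|=1$. Assume that for $(t,x)$ near
$0$ they belong to $\cQ$ and satisfy \eqref{psi}. The estimate
\begin{equation}
\|u\|_{L^2}\lesssim\|(D_t+a(t,x,D)+ib(t,x,D))u\|_{L^2},
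\label{l2}
\end{equation}
for test functions $u$ supported sufficiently close to $0$, holds for all such
$a,b$ if and only if $\cQ$ is quasianalytic.
\label{dc}
\end{thm}

In particular the estimate fails in every Gevrey class $G^\sigma$,
$\sigma>1$. The negative half of Theorem~\ref{dc} is an adaptation of Lerner's
example \cite{L2}. All our results are local; we do not address semiglobal
solvability.

The proof of Theorem~\ref{evol} uses no multiplier. Away from the sign changes
of $q$ we integrate along rays, as in \cite{MMT}. Near a sign change we
restrict $Tu$ to the product of a time interval with a bicharacteristic of
$q_{t_0}$, where it solves a Cauchy--Riemann equation with a potential. We
enlarge this box until the potential has a large fixed mass. Then \eqref{psi}
and \eqref{F} make $Tu$ exponentially smaller at the center of the box than on
average over it. The boxes have all sizes and directions, and summing them
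without a logarithmic loss requires a covering lemma.

Several ingredients come from earlier work. The signed distance function is
Dencker's \cite{D}. Cauchy--Riemann equations on two dimensional
bicharacteristics appear in H\"ormander's treatment of condition $(P)$
\cite[Chapter 26]{H}. The use of the Noetherian property to obtain uniform
inequalities for analytic families goes back to Bautin, see \cite{RY}.

\section{The Hamilton flow}

In this section we derive the equation for $Tu$ along the flow and treat the
points which are far from the sign changes of $q$.

Part (b) of Theorem~\ref{evol} follows from part (a) by the Hahn--Banach
theorem, and the first inequality in \eqref{est} holds because the flow
preserves measure. For the second inequality we take $\int_0^t\gamma$ as a new
time variable. Then $\gamma=1$ and the time interval is $[0,\kappa]$.
Multiplying $u$ by cutoffs which increase to $1_{(0,\kappa)}$, we may assume
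that $u$ vanishes near both ends.

We use a large constant $K$, and $\kappa$ is small depending on $K$. In
Sections 2--5 the constants $C$ and the implicit constants are independent of
$K$ and $\kappa$, unless we write $\lesssim_K$. By $o(1)$ we mean a quantity
which, for fixed $K$, tends to zero with $\kappa$ uniformly in all other
variables.

For $V=(V_x,V_\xi)\in\RR^{2n}$ let $\cD_V=-iV\cdot\p_X-\xi\cdot V_x$. Define
\[
v(t,X)=e^{-i\psi(t,X)}Tu(t,X^t),\qquad
\psi(t,X)=\int_0^t(\xi\cdot a_\xi-a)(t',X^{t'})\,dt',
\]
and the majorants
\[
U(t,X)=\int\frac{|v(t,Y)|}{\langle X-Y\rangle^{2n+1}}\,dY,\qquad
F(t,X)=\int\frac{|Tf(t,Y^t)|}{\langle X-Y\rangle^{2n+1}}\,dY .
\]
Then $\|F\|_{L^1L^2}\lesssim\|f\|_{L^1L^2}$. Also
\begin{equation}
U(t,X)\lesssim\langle X-Y\rangle^{2n+1}U(t,Y),
\label{lc}
\end{equation}
and likewise for $F$.

\begin{lem}
We have $|v|\lesssim U$, $|\cD_Vv|\lesssim|V|U$ and
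\begin{equation}
\p_tv=qv+\cD_{H_q}v+O(U+F).
\label{veq}
\end{equation}
\end{lem}

\begin{proof}
We argue as in \cite{T}, \cite{MMT}. If $\ell$ is affine then
$T\ell^wu=(\ell+\cD_{H_\ell})Tu$. Write $Tu(X)=\langle u,\varphi_X\rangle$,
where $\varphi_X$ is a Gaussian translated to $X$ in phase space, and let
$a_X$ be the first order Taylor polynomial of $a$ at $X$. By \eqref{sym},
$(a-a_X)^w\varphi_X$ is the translate to $X$ of a function in a bounded subset
of $\mathcal S$. So its transform decays rapidly away from $X$, and since $T$
is an isometry,
\[
|Ta^wu-(a+\cD_{H_a})Tu|(X)\lesssim\int\langle X-Y\rangle^{-2n-1}|Tu(Y)|\,dY.
\]
For the same reason this bound holds with $b$ in place of $a$, and also for
$|Tu|$ and $|V|^{-1}|\cD_VTu|$. The flow preserves measure and is bilipschitz
by Gronwall's inequality. Hence the right side, evaluated at $X^t$, is
$O(U(t,X))$.

By the definition of $\psi$ we have
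$D_tv=e^{-i\psi}((D_t+a+\cD_{H_a})Tu)(X^t)$. The identity
$d_X\psi=\xi^tdx^t-\xi\,dx$ gives $\cD_Vv=e^{-i\psi}(\cD_{V^t}Tu)(X^t)$, where
$V^t=d\chi(t,0)V$. Since $\chi$ is canonical, $V=H_q$ corresponds to
$V^t=H_b$. The lemma follows.
\end{proof}

We extend $v$, $U$ and $F$ by zero to all $t\in\RR$, and we put
\[
q=-K/\kappa\quad\text{for }t<0,\qquad q=K/\kappa\quad\text{for }t>\kappa .
\]
This preserves \eqref{psi}, \eqref{F}, \eqref{veq} and the bound
$\|\nabla^2q\|\le1$. At the point $X$ we measure time by
\[
s_X(I)=\int_Ig(t,X)\,dt,\qquad g=1+|\nabla q|,
\]
and we write $s_X(t,t')$ if $I$ has endpoints $t,t'$. We often use without
comment that
\begin{equation}
|s_X(I)-s_Y(I)|\le|I|\,|X-Y| .
\label{clock}
\end{equation}

Following \cite{D}, let
\[
\Omega_+(t)=\bigcup_{t'\le t}\{q_{t'}>0\},\qquad
\Omega_-(t)=\bigcup_{t'\ge t}\{q_{t'}<0\},
\]
\[
\delta(t,X)=\dist(X,\Omega_+(t)^c)-\dist(X,\Omega_-(t)^c)\in[-\infty,\infty].
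\]
The sets $\Omega_\pm(t)$ are open, and they are disjoint by \eqref{psi}. We
have $\pm q_t\ge0$ on $\Omega_\pm(t)$ and $q_t=0$ elsewhere. A zero of $q_t$
with nonzero gradient lies in neither set. The function $\delta$ is
nondecreasing in $t$. It is infinite for $t\notin[0,\kappa]$, and it is
$1$-Lipschitz in $X$ where it is finite. Taylor's formula gives
\begin{equation}
|q|\le g|\delta|+\delta^2,\qquad\qquad
\pm q\ge hg-h-h^2\quad\text{if }\pm\delta\ge h>0 .
\label{dq}
\end{equation}

We call $(t,X)$ an \emph{inner point} if $|\delta(t',X)|\le K$ whenever
$s_X(t,t')\le K^{-1}$.

\begin{lem}
If $(t,X)$ is not an inner point, then
\[
|v(t,X)|\lesssim\int e^{-Ks_X(t,t')}(gU+F)(t',X)\,dt'.
\]
\label{outer}
\end{lem}

\begin{proof}
We may assume $t\in[0,\kappa]$. Up to reversing time and the sign of $q$, we
have $\delta(t,X)\ge-K$, and $\delta(t_1,X)>K$ for some $t_1\ge t$ with
$s_X(t,t_1)\le K^{-1}$. By \eqref{dq}, $q\ge-Kg-K^2$ on $[t,t_1]$ and
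$q\ge Kg-2K^2$ after $t_1$. Hence $\int_t^{t'}q\ge Ks_X(t,t')-3$ for
$t\le t'\le\kappa$. Now integrate $\p_tv=qv+O(gU+F)$ backwards from time
$\kappa$.
\end{proof}

\section{Leaves and boxes}

Here we cover the inner points by boxes built on the bicharacteristics of $q$.
Condition \eqref{F} is not used in this section. We first show that
\eqref{psi} aligns the gradients of $q$ at different times.

\begin{lem}
Let $q(t_0,Z)=0$ and $\nabla q(t_0,Z)=G\omega$, with $G>0$ and $|\omega|=1$.
Then at $(t,Z)$, for every $t$, we have $(t-t_0)q\ge0$ and
\[
\big|\nabla q-|\nabla q|\,\omega\big|^2\le8|q|\,(1+|\nabla q|/G).
\]
\label{align}
\end{lem}

\begin{proof}
By symmetry let $t>t_0$. Since $Z$ is a limit of points where $q_{t_0}>0$, we
have $q(t,Z)\ge0$. We may assume that $\nabla q(t,Z)=G'\omega'$ with $G'>0$,
$|\omega'|=1$ and $\omega'\ne\omega$. Let $h=\frac12\min(G,G')$ and
$X=Z+h(\omega-\omega')$. Then
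$q(t_0,X)\ge\frac12(hG-h^2)|\omega-\omega'|^2>0$. Therefore
\[
0\le q(t,X)\le q(t,Z)-\tfrac14hG'|\omega-\omega'|^2 ,
\]
which gives the claim.
\end{proof}

For $(t_0,Z)$ as in the lemma, the \emph{leaf} based at $(t_0,Z)$ is the curve
\[
\cC(y)=\exp(yG^{-1}H_{q_{t_0}})Z .
\]
It lies in $\{q_{t_0}=0\}$. We only use arcs with $|y|=o(G)$, and on these
$\cC'(y)=\cC'(0)+o(1)$, where $|\cC'(0)|=1$. To a leaf we attach
\[
I(\rho)=\{t:s_Z(t,t_0)\le\rho\},\qquad
\cT(\rho,r)=\cC([-\rho,\rho])+\{|Y|\le r\},
\]
\[
\Theta(\rho)=\int_{I(\rho)}\sup_{|y|\le\rho}|q(t,\cC(y))|\,dt .
\]
The tube $\cT(\rho,r)$ has volume comparable to $(\rho+r)r^{2n-1}$, and
$\Theta$ is continuous and nondecreasing. The leaf is \emph{slow at scale
$\rho$} if
\[
K^{-3}\le\rho\le\kappa^{1/2}G,\qquad\Theta(\rho)\le K .
\]
In that case $I(\rho)\subset[-\kappa,2\kappa]$, because of the way $q$ was
extended. From now on $R=K^4$.

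\begin{lem}
There is a constant $0<\e_0<1/10$ such that the following holds for every leaf
which is slow at scale $\rho$.

a) $|\delta(t,\cC(y))|\le10K/\rho$ for $t\in I(3\rho/4)$ and $|y|\le\rho$.

b) $|\delta(t,X)-\delta(t',X)|\lesssim K/\rho$ for $t,t'\in I(\rho/2)$ and
$X\in\cT(\rho,5R)$.

c) Let $\cC_1$ be a second leaf, based at a time $t_1\in I(\rho/4)$, and let
\[
K^{-3}\le\rho_1\le\min(\e_0\rho,\kappa^{1/2}G_1).
\]
Suppose that $|\cC_1(y_1)-\cC(y_0)|\le r\le4R$, where $|y_1|\le\rho_1$ and
$|y_0|\le\rho/4$. Then $\Theta_1(\rho_1)<K$. Moreover, for $|y|\le\rho_1$ the
point $\cC_1(y)$ is within distance $r+1$ of some $\cC(y')$ with
$|y'-y_0|\le2|y-y_1|$.
\label{comp}
\end{lem}

\begin{proof}
a) If $\delta(t,\cC(y))>10K/\rho$, then the same is true on the right
component of $I(\rho)\setminus I(3\rho/4)$. By \eqref{dq} the integral of
$q(\cdot,\cC(y))$ over this component is at least $\frac52K-o(1)$, a
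contradiction. The lower bound is symmetric.

b) Choose $t_-<t_+$ in the two components of $I(3\rho/4)\setminus I(\rho/2)$
with $g(t_\pm,Z)\ge\rho/(12\kappa)$. On the ball of radius
$10\rho\kappa^{-1/2}$ about $Z$ we then have
$|\nabla q_{t_\pm}|\gtrsim\rho/\kappa$. By (a), $q_{t_\pm}$ has a zero within
distance $10K/\rho$ of $Z$. So on the concentric ball of radius
$\rho\kappa^{-1/2}$ the function $\delta(t_\pm,\cdot)$ is the signed distance
to a smooth graph with curvatures $O(\kappa/\rho)$, and its Hessian is
$O(\kappa/\rho)$.

The difference $\Delta=\delta(t_+,\cdot)-\delta(t_-,\cdot)$ is nonnegative.
Hence for $X'\in\cC([-\rho,\rho])$ and $|X-X'|\le5R$,
\[
\Delta(X)\le\Delta(X)+\Delta(2X'-X)\le2\Delta(X')+C\kappa R^2/\rho\lesssim K/\rho .
\]
Now use the monotonicity of $\delta$.

c) Parametrize both curves by the arclength $\ell$, starting from $\cC_1(y_1)$
and $\cC(y_0)$. Let $r(\ell)$ be the distance between corresponding points,
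and let $X$ be the point on $\cC_1$. We have $\delta(t_1,X)=0$. So as long as
$r(\ell)\le5R$, part (b) gives
\begin{equation}
|\delta(t,X)|\lesssim K/\rho,\qquad t\in I(\rho/2).
\label{thin}
\end{equation}
In particular $|q(t_0,X)|\lesssim GK/\rho$. We apply Lemma~\ref{align} at the
zero $(t_1,X)$. It shows that the directions of $\nabla q(t_0,X)$ and
$\nabla q(t_1,X)$ differ by at most
\[
C\Big(\frac K\rho\Big(\frac1G+\frac1{G_1}\Big)\Big)^{1/2}=\frac{o(1)}{\rho_1}.
\]
The direction of $\nabla q_{t_0}$ varies by $O(R/G)=o(1)/\rho_1$ between the
two corresponding points. Thus $|r'(\ell)|\le o(1)/\rho_1$, and by continuity
$r(\ell)\le r+1$ along all of $\cC_1([-\rho_1,\rho_1])$.

Finally $I_1(\rho_1)\subset I(\rho/2)$. So \eqref{thin} and \eqref{dq} give
$\Theta_1(\rho_1)\le CK\rho_1/\rho+o(1)$, which is less than $K$ if $\e_0$ is
small.
\end{proof}

Let $\e_1\le\e_0^2/100$ be a small constant, independent of $K$, which will be
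fixed in Lemma~\ref{weight}. Let $\e_2=\e_0\e_1/10$. A \emph{box} is a leaf
together with a number $\rho$ such that
\begin{equation}
\rho\ge K^{-2},\qquad\Theta(\rho)=K,\qquad\rho/G\le K|I(\e_2\rho)| .
\label{box}
\end{equation}
Then $\rho/G\le3K\kappa$, so the leaf is slow at scale $\rho$. We set
\[
B^0=I(\e_2\rho)\times\cT(\e_2\rho,1),\qquad
B^j=I(j\e_1\rho)\times\cT(j\e_1\rho,2R),\quad j=1,2 .
\]
The objects belonging to a box $\nu$ carry the index $\nu$; its base point is
$(t_\nu,Z_\nu)$.

\begin{prop}
There is a countable family of boxes such that the sets $B^1_\nu$ cover the
inner points and $\sum_\nu1_{B^2_\nu}\lesssim_K1$.
\label{cover}
\end{prop}

\begin{proof}
We first show that for each inner point $(t,X)$ there is a box with
\begin{equation}
t\in I(\e_2\rho),\qquad|X-Z|\le R .
\label{center}
\end{equation}
For $\sigma=2^jK^{-2}$, $j\ge0$, let $J_\sigma=\{t':s_X(t,t')\le\sigma\}$.
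Suppose that
\begin{equation}
|\delta(\cdot,X)|\le R\quad\text{on }J_\sigma .
\label{ind1}
\end{equation}
Then $J_\sigma\subset[0,\kappa]$. Choose $t_\sigma\in J_\sigma$ with
$g(t_\sigma,X)\ge2\sigma/|J_\sigma|$, and a zero $Z_\sigma$ of $q_{t_\sigma}$
within distance $|\delta(t_\sigma,X)|$ of $X$. They define a leaf $\cC_\sigma$
with $G_\sigma\ge\sigma/|J_\sigma|\ge\sigma/\kappa$. Suppose also that
\begin{equation}
\cC_\sigma\text{ is slow at scale }4\sigma/\e_2 .
\label{ind2}
\end{equation}
Both statements hold for $\sigma=K^{-2}$. Indeed, since $(t,X)$ is inner, we
have $|\delta|\le3K$ on the set over which $\Theta_\sigma(4\sigma/\e_2)$ is
computed, and we can use \eqref{dq}.

Let $\Lambda=100/(\e_0\e_2)$, and take $K\geq\Lambda$. If
$\Theta_\sigma(\Lambda\sigma)\ge K$, choose
$\rho\in[4\sigma/\e_2,\Lambda\sigma]$ with $\Theta_\sigma(\rho)=K$. Then
$J_\sigma\subset I(\e_2\rho)$ and $\rho/G_\sigma\le\Lambda|J_\sigma|$, so we
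have a box satisfying \eqref{center}. Otherwise $\cC_\sigma$ is slow at scale
$\Lambda\sigma$. Then Lemma~\ref{comp}(b) gives \eqref{ind1} for $2\sigma$,
since $K+CK^3\le R$, and Lemma~\ref{comp}(c) gives \eqref{ind2} for $2\sigma$.
The process stops because $J_\sigma\subset[0,\kappa]$.

Next suppose that $B^2_\mu$ meets $B^2_\nu$. If $\rho_\mu\le\e_0\rho_\nu$,
then Lemma~\ref{comp}(c) gives $\Theta_\mu(\rho_\mu)<K$, contrary to
\eqref{box}. By symmetry $\e_0<\rho_\mu/\rho_\nu<\e_0^{-1}$. We can therefore
apply Lemma~\ref{comp}(c) with $\cC=\cC_\nu$, $\cC_1=\cC_\mu$ and
$\rho_1=\e_0\min(\rho_\mu,\rho_\nu)\ge2\e_1\rho_\mu$. It gives
\begin{equation}
B^0_\mu\subset I_\nu(\rho_\nu)\times\cT_\nu(\rho_\nu,5R).
\label{eng}
\end{equation}
If $B^0_\mu$ meets $B^0_\nu$, we may take $r=2$ in that lemma. It then shows
that every point which satisfies \eqref{center} for $\mu$ lies in $B^1_\nu$.

Now take a maximal family of boxes with disjoint sets $B^0_\nu$. It is
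countable, and by the last remark the sets $B^1_\nu$ cover the inner points.
With respect to $g(t,Z_\nu)\,dt\,dX$, the set on the left of \eqref{eng} has
measure $\gtrsim\rho_\nu^2$ and the set on the right has measure
$\lesssim_K\rho_\nu^2$. This bounds the overlap.
\end{proof}

\section{Kernel bounds}

In this section we fix a box and estimate $v$ on $B^1$ by means of a weighted
Cauchy kernel. We write
\[
I=I(\rho)=[t_-,t_+],\qquad\cT^*=\cT(2A\rho,2R),
\]
where $A$ is a large constant, independent of $K$, which is fixed in
Lemma~\ref{weight}.

\begin{prop}
There is $\theta>0$, independent of $K$, such that for each box we have
\begin{equation}
|v(t,X)|\le h(X)+\frac{K^C}{|\cT^*|}\int_{\cT^*}
\Big(e^{-\theta K}\sup_IU+e^{CK}\int_IF\,dt'\Big)dX'
\label{loc}
\end{equation}
on $B^1$, where the function $h$ satisfies
\begin{equation}
\|h\|_{L^2}^2\lesssim_K\|1_{B^2}F\|_{L^1L^2}^2+\iint_{B^2}\sup_{t'}U(t',X)^2\,dt\,dX .
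\label{hb}
\end{equation}
\label{local}
\end{prop}

We rescale the box by setting
\[
X(y)=\cC(\rho y),\qquad c(t,y)=q(t,X(y)),\qquad
s(t)=\frac1\rho\int_{t_0}^tg(t',Z)\,dt' .
\]
Thus $s(t_\pm)=\pm1$. By Lemma~\ref{align}, $sc\ge0$. By
Lemma~\ref{comp}(a) and \eqref{dq},
\begin{equation}
\int_{|s|\le\e}\sup_{|y|\le1}|c|\,dt\le20\e K+o(1),\qquad0<\e\le3/4 .
\label{mid}
\end{equation}
The next lemma is the only place where \eqref{F} is used.

\begin{lem}
For $1\le L\le G/\rho$ and all $t$,
\[
\|c(t,\cdot)\|_{C^2[-L,L]}\lesssim L^{N-1}\int_{-1}^1|c(t,y)|\,dy .
\]
\label{doub}
\end{lem}

\begin{proof}
Let $\phi(y)=c(t,Ly)$. Since $L\rho/G\le1$, \eqref{F} gives
$|\phi^{(N)}|\le C_0\sum_{j<N}|\phi^{(j)}|$. By Gronwall's inequality,
$\|\phi\|_{C^N[-1,1]}\lesssim m:=\sum_{j<N}|\phi^{(j)}(0)|$. We compare $\phi$
with its Taylor polynomial of degree $N-1$ and use the equivalence of norms on
such polynomials. For $0<\lambda\le1$ this yields
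\[
\lambda^Nm\lesssim\int_{-\lambda}^\lambda|\phi|\,dy+\lambda^{N+1}m .
\]
Hence $m\lesssim\lambda^{-N}\int_{-\lambda}^\lambda|\phi|$, first for small
$\lambda$ and then for all $\lambda\le1$. Take $\lambda=1/L$.
\end{proof}

We now remove the potential $c$ by a weight which is very negative at the
center of the box and nonnegative on its boundary.

\begin{lem}
The constants $A$, $\e_1$ and $\theta$ can be chosen so that there is a
Lipschitz function $\Psi$ on $I\times[-\frac32A,\frac32A]$ with
\[
(\p_t-\dot sD_y)\Psi=c,\qquad|\Psi|+|\p_y\Psi|\le CK,
\]
\[
\Re\Psi\ge0\ \text{ if }t=t_\pm\text{ or }|y|\ge A,\qquad
\Re\Psi\le-\theta K\ \text{ if }|s|,|y|\le\e_1 .
\]
\label{weight}
\end{lem}

\begin{proof}
In this proof the implicit constants do not depend on $A$ or $\e_1$. Let
$z=s+iy$, so that $\p_t-\dot sD_y=2\dot s\,\p_{\bar z}$. Let $\beta_1\ge0$ be a
standard cutoff in $(-2A,2A)$, equal to $1$ on $[-\frac32A,\frac32A]$. Define
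\[
\phi(t,y)=\int_I\int k(z,z')\beta_1(y')c(t',y')\,dy'dt',
\]
\[
k(z,z')=\frac18\Big(\cot\frac\pi4(z-z')+\cot\frac\pi4(z+\bar z'-2)\Big).
\]
In the strip $|s|<1$ the function $k-(2\pi(z-z'))^{-1}$ is holomorphic in $z$.
Hence $(\p_t-\dot sD_y)\phi=\beta_1c$.

For fixed $s,s'$ the kernel $k$ is a function of $y-y'$. Up to a uniformly
bounded function, it is a sum of three terms $(2\pi(\sigma+i(y-y')))^{-1}$
with $\sigma$ real. Convolution with such a term maps $C^1\cap L^1$ to
$L^\infty$, uniformly in $\sigma$. Lemma~\ref{doub} and $\Theta(\rho)=K$ thus
give
\begin{equation}
|\phi|+|\p_y\phi|\lesssim A^NK .
\label{phib}
\end{equation}

For $s=\pm1$ the kernel is purely imaginary, so $\Re\phi=0$ at $t=t_\pm$. At
$z=0$ we have
\[
\Re k(0,z')=-\frac14\,\frac{\sin(\pi s'/2)\cosh(\pi y'/2)}{\cosh^2(\pi y'/2)-\cos^2(\pi s'/2)} ,
\]
so $c\Re k(0,z')\le0$ everywhere. By \eqref{mid}, the times with
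$|s'|\ge1/100$ contribute at least $K/2$ to $\Theta(\rho)$. Together with
Lemma~\ref{doub} for $L=1$, this shows that
\[
\Re\phi(t_0,0)\le-4\theta K,
\]
where $\theta>0$ is independent of $A$.

Let $\Psi=\phi+\theta K\cos z$. In the strip,
$\Re\cos z\ge\frac12\cosh y$. By \eqref{phib} we can fix $A$ so large that
$\Re\Psi\ge0$ for $|y|\ge A$. For $|s|,|y|\le\e_1$, the equation for $\phi$
and the bounds \eqref{phib}, \eqref{mid} give
\[
|\Psi(t,y)-\Psi(t_0,0)|\lesssim\e_1A^NK+o(1).
\]
We fix $\e_1$ so small that the left side is at most $2\theta K$.
\end{proof}

From now on constants may depend on $A$ and $\e_1$. Let
\[
\eta_0(t)=1+g(t,Z)/G,\qquad
\eta(t)=\eta_0(t)+\Big(\eta_0(t)\sup_{|y|\le25A}|c(t,y)|\Big)^{1/2}.
\]
Lemma~\ref{align} shows that, at $(t,X(y))$,
\begin{equation}
\Big|H_q-|H_q|\frac{X'(y)}{|X'(y)|}\Big|\lesssim\eta(t),\qquad|y|\le25A .
\label{tan}
\end{equation}
By Lemma~\ref{doub}, the Cauchy--Schwarz inequality and the last condition in
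\eqref{box},
\begin{equation}
\int_I\eta\,dt=o(1),\qquad
\Big(\int_{I(2\e_1\rho)}\eta\,dt\Big)^2\lesssim_K|I(2\e_1\rho)| .
\label{eta}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{local}]
Let $\omega(y)=\rho G^{-1}\nabla q(t_0,X(y))$, so that
$X'=(\omega_\xi,-\omega_x)$, and let $e(t,y)=g(t,X(y))/|\omega(y)|$. Then for
$|y|\le2A$,
\[
e>0,\qquad e(t,0)=\dot s,\qquad|\p_ye|\lesssim\eta,\qquad
|\nabla q(t,X(y))-e\omega|\lesssim\eta .
\]
Fix $Y$ with $|Y|\le3R$. At the point $X(y)+Y$ we have
\[
H_q=eX'+O(R\eta),\qquad q=c+e\,\omega\cdot Y+O(R^2\eta).
\]
Put $w(t,y)=e^{i\vartheta(y)}v(t,X(y)+Y)$, where
$\vartheta'=\omega\cdot Y-\xi\cdot\omega_\xi$ and $\xi$ is the second component
of $X(y)+Y$. Then $D_yw=e^{i\vartheta}(\omega\cdot Y+\cD_{X'})v$. Hence
\eqref{veq} becomes
\[
(\p_t-eD_y-c)w=O(F+R^2\eta U).
\]
Here and below $U$ and $F$ are evaluated at $(t,X(y)+Y)$.

Let $\beta$ be a cutoff in $(-\frac32A,\frac32A)$, equal to $1$ on $[-A,A]$,
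and let $w_1=\beta\exp(-\Psi)w$. By Lemma~\ref{weight},
$|w_1|\le e^{CK}U$, and $|w_1|\lesssim U$ at $t=t_\pm$. Moreover
\[
(\p_t-eD_y)w_1=f_1+f_2,\qquad|f_1|\le e^{CK}(F+\eta U),\qquad
|f_2|\lesssim1_{|y|\ge A}(\dot s+\eta)U .
\]
Here $f_2$ is the term in which $\beta$ is differentiated, while $f_1$ includes
the term $(e-\dot s)(D_y\Psi)w_1$.

Fix $(t_*,y_*)$ with $|s(t_*)|,|y_*|\le\e_1$. We freeze the coefficient at
$y_*$ and set
\[
e_*(t)=e(t,y_*),\qquad\zeta=\int_{t_*}^te_*\,dt'+i(y-y_*).
\]
Then $(2\pi\zeta)^{-1}$ is a fundamental solution of $\p_t-e_*D_y$ with pole at
$(t_*,y_*)$. We apply it to $w_1$, and integrate by parts in $y$ in the term
$(e-e_*)D_yw_1$. This gives
\begin{equation}
\begin{split}
2\pi w_1(t_*,y_*)=\Big[\int\frac{w_1}\zeta\,dy\Big]_{t_-}^{t_+}
&-\int_I\int\frac{f_1+f_2+i(\p_ye)w_1}\zeta\,dy\,dt\\
&-\int_I\int\frac{e-e_*}{\zeta^2}\,w_1\,dy\,dt .
\end{split}
\label{cauchy}
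\end{equation}

By \eqref{eta}, $\Re\zeta=s(t)-s(t_*)+o(1)$. So $|\zeta|\ge\e_1/2$ outside the
square $|s|,|y|\le2\e_1$. The boundary terms in \eqref{cauchy} and the
integrals over the complement of this square are therefore bounded by
\[
C\int_{-2A}^{2A}\Big(\sup_IU+e^{CK}\int_IF\,dt\Big)dy .
\]
By \eqref{lc} we can replace this integral by $K^C$ times the average over
$\cT^*$, because $|\cT^*|\le K^C\rho$. Since $|w|\le e^{-\theta K}|w_1|$ at
$(t_*,y_*)$, these terms produce the second term in \eqref{loc}. Call that
term $m$; it does not depend on $Y$.

Inside the square $f_2=0$. For each $t\neq t_*$, the $y$ integrals are
dominated by the maximal operators
\[
\sup_{\sigma\ne0}\Big|\int\frac{\varphi(y)\,dy}{\sigma+i(y-y_*)}\Big|,\qquad
\sup_{\sigma\ne0}\Big|\int\frac{(e(t,y)-e(t,y_*))\varphi(y)\,dy}{(\sigma+i(y-y_*))^2}\Big| ,
\]
applied to functions $\varphi$ which do not depend on $(t_*,y_*)$. Up to errors
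controlled by the Hardy--Littlewood maximal function, these are the maximal
truncations of the Hilbert transform and of Calder\'on's first commutator.
Their norms on $L^2$ are $O(1)$ and $O(\|\p_ye\|_{L^\infty})=O(\eta(t))$
respectively \cite{C}.

Define $h(X)=\sup_{t\in I(\e_1\rho)}(|v(t,X)|-m)_+$ on $\cT(\e_1\rho,2R)$, and
$h=0$ elsewhere. Then \eqref{loc} holds. By Minkowski's inequality and
\eqref{lc} we obtain, in the original variable $y$,
\[
\|h(\cC(y)+Y)\|_{L^2(|y|\le\e_1\rho)}\lesssim_K
\int_{I(2\e_1\rho)}\|F(t)+\eta(t)U(t)\|_{L^2(\cT(2\e_1\rho,2R))}\,dt .
\]
We square this and integrate over $|Y|\le3R$. Each point of $\cT(\e_1\rho,2R)$
is within $3R$ of $\cC(y)$ for a set of $y\in[-\e_1\rho,\e_1\rho]$ of measure
$\gtrsim K^{-2}$. Hence \eqref{hb} follows from \eqref{eta}.
\end{proof}

\section{The maximal function}

It remains to sum the averages in \eqref{loc}. A supremum over all boxes would
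lead to a maximal function of Nikodym type, since the tubes through a point
have many directions. An $\ell^2$ sum over all boxes would lose the number of
scales. We therefore take the supremum over time intervals on which the tubes
are parallel, and the $\ell^2$ sum over these intervals.

For a unit speed $C^1$ curve $\Gamma:[-\ell,\ell]\to\RR^{2n}$ and a compact
interval $J\subset[-2\kappa,3\kappa]$, let
\[
E(J,\Gamma)=\int_J\sup_{|y|\le\ell}
\big|H_q(t,\Gamma(y))-|H_q(t,\Gamma(y))|\,\Gamma'(y)\big|\,dt .
\]
Translating $\Gamma$ by $Y$ changes $E$ by at most $2|J||Y|$. We call $J$
\emph{coherent at $X$} if there is such a curve with
\[
\Gamma(0)=X,\qquad\ell=10A\,s_X(J),\qquad E(J,\Gamma)<1 .
\]
This condition passes to subintervals, and it is open in $X$ and in the
endpoints of $J$. It holds, with $\Gamma$ a segment, if $s_X(J)\le1/4$.

Let $\tau_0=-2\kappa$, and let $\tau_{j+1}$ be the supremum of those
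$t\le3\kappa$ for which $[\tau_j,t]$ is coherent at $X$. The intervals
$W_j=[\tau_j,\tau_{j+1})$ form a finite partition $\cW(X)$ of
$[-2\kappa,3\kappa)$, which depends measurably on $X$. It has the following
properties.

(i) Each $W_j$ except the last has $s_X(W_j)\ge1/4$. Compact subintervals of
$W_j$ are coherent at $X$.

(ii) An interval which is coherent at $X$ meets at most two members of
$\cW(X)$. Otherwise it would contain some $[\tau_j,\tau_{j+1}]$ with
$\tau_{j+1}<3\kappa$, which contradicts openness.

(iii) If $\Gamma(0)=X$, $E(J,\Gamma)\le L$ and $10As_X(J)\le L\ell$, where
$L\ge1$, then $J$ meets $O(L)$ members of $\cW(X)$. Indeed, $J$ splits into
$O(L)$ coherent intervals.

Let
\[
\Sigma=\{(X,W):X\in\RR^{2n},\ W\in\cW(X)\},
\]
with Lebesgue measure in $X$ and counting measure in $W$. On $\Sigma$ we define
\[
\hat v=\sup_{t\in W}|v(t,X)|,\qquad\hat U=\sup_{t\in W}U(t,X),\qquad
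\hat F=\int_WF(t,X)\,dt .
\]

\begin{lem}
We have $\|\hat U\|_{L^2(\Sigma)}\lesssim\|\hat v\|_{L^2(\Sigma)}<\infty$ and
$\|\hat F\|_{L^2(\Sigma)}\le\|F\|_{L^1L^2}$.
\label{hats}
\end{lem}

\begin{proof}
The bound for $\hat F$ is Minkowski's inequality. The norm of $\hat v$ is
finite because $v$ decays rapidly, while by (i) the cardinality of $\cW(X)$
grows at most linearly in $X$.

Since $g\ge1$, \eqref{clock} gives $s_X\le(1+|X-Y|)s_Y$. Translating curves and
using (i) and (iii), we see that each member of $\cW(Y)$ meets
$O(\langle X-Y\rangle)$ members of $\cW(X)$. Therefore
\[
\|\hat U(X,\cdot)\|_{\ell^2}\lesssim
\int\langle X-Y\rangle^{-2n-\frac12}\|\hat v(Y,\cdot)\|_{\ell^2}\,dY,
\]
and we conclude by Young's inequality.
\end{proof}

If $X\in\cT^*_\nu$, then $I_\nu$ is coherent at $X$. To see this, translate the
leaf by at most $2R$ so that it passes through $X$, and use \eqref{tan} and
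\eqref{eta}. By (ii), the set
\[
\Sigma_\nu=\{(X,W):X\in\cT^*_\nu,\ W\cap I_\nu\ne\emptyset\}
\]
has measure between $|\cT^*_\nu|$ and $2|\cT^*_\nu|$.

\begin{prop}
For the boxes of Proposition~\ref{cover}, the maximal operator
\[
\cM\Phi=\sup_\nu\frac{1_{\Sigma_\nu}}{|\Sigma_\nu|}\int_{\Sigma_\nu}|\Phi|
\]
has norm $O(1)$ on $L^2(\Sigma)$.
\label{max}
\end{prop}

\begin{proof}
Call two boxes $\mu,\nu$ \emph{linked} if for some
$X\in\cT^*_\mu\cap\cT^*_\nu$ the times $t_\mu$ and $t_\nu$ belong to the same
$W\in\cW(X)$. We claim that
\begin{equation}
\Big|\bigcup\{\Sigma_\mu:\mu\text{ is linked to }\nu,\ \rho_\mu\le\rho_\nu\}\Big|
\lesssim|\Sigma_\nu| .
\label{vit}
\end{equation}

Let $\mu$, $X$, $W$ be as above. The time $t_\nu$ divides $I_\nu$ into two
closed halves. Since $I_\nu$ meets at most two members of $\cW(X)$, one of the
halves, say $I_\nu'$, is contained in $W$. The same is true for $\mu$. The
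convex hull $J$ of $I_\mu'\cup I_\nu'$ is coherent at $X$. Let $\Gamma$ be a
corresponding curve; it has $\ell\ge9A\rho_\nu$.

We compare $\Gamma$ with the leaf of $\nu$. Let $\Gamma_1$ be this leaf,
parametrized by arclength from a point of $\cC_\nu([-2A\rho_\nu,2A\rho_\nu])$
within $2R$ of $X$. The functions
\[
\bar H=\int_{I_\nu'}H_q\,dt,\qquad\bar g=\int_{I_\nu'}|H_q|\,dt
\]
have Lipschitz constant at most $3\kappa$. For $|y|\le5A\rho_\nu$ we have
$\bar g=(1+o(1))\rho_\nu$ on both curves, and
\[
|\bar H(\Gamma)-\bar g(\Gamma)\Gamma'|\le1,\qquad
|\bar H(\Gamma_1)-\bar g(\Gamma_1)\Gamma_1'|\le1 .
\]
Hence $|\Gamma'-\Gamma_1'|\le3\rho_\nu^{-1}(1+3\kappa|\Gamma-\Gamma_1|)$. By
Gronwall's inequality, $|\Gamma-\Gamma_1|\le3R$ for $|y|\le5A\rho_\nu$. The
same argument applies to $\mu$. Consequently
\begin{equation}
\cT^*_\mu\subset\Gamma([-5A\rho_\mu,5A\rho_\mu])+\{|Y|\le5R\}
\subset\cT_\nu(8A\rho_\nu,8R).
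\label{par}
\end{equation}

Now let $X'\in\cT^*_\mu$. By \eqref{par}, some arc of $\Gamma$ of half length
$\ell/3$, translated by at most $5R$, is centered at $X'$. Also
$s_{X'}(J)=(1+o(1))s_X(J)$. By (iii), $J$ meets $O(1)$ members of $\cW(X')$.
Since $J$ contains $t_\mu$ and $t_\nu$, the members of $\cW(X')$ which meet
$I_\mu$ are within $O(1)$ places of the one containing $t_\nu$. So the union in
\eqref{vit} lies over $\cT_\nu(8A\rho_\nu,8R)$ and has $O(1)$ points in each
fiber. This proves \eqref{vit}.

From a finite set of boxes, select one with the largest $\rho$, discard all
those linked to it, and repeat. If $(X,W)\in\Sigma_\nu$, then $t_\nu$ belongs
to $W$ or to one of its two neighbors. Hence no point lies in more than three
of the selected sets $\Sigma_\nu$. Together with \eqref{vit} this shows that
$\cM$ is of weak type $(1,1)$, by the usual Vitali argument. We conclude by
interpolation with the trivial $L^\infty$ bound.
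\end{proof}

\begin{proof}[Proof of Theorem~\ref{evol}]
At points which are not inner we use Lemma~\ref{outer} and (i). At inner points
we use Propositions~\ref{cover} and~\ref{local}. We find that at $(X,W_j)$,
\[
\begin{split}
\hat v\le{}&C\sum_ke^{-|j-k|}(K^{-1}\hat U+\hat F)(X,W_k)\\
&+K^C\cM(e^{-\theta K}\hat U+e^{CK}\hat F)
+\Big(\sum_\nu1_{\Sigma_\nu}h_\nu^2\Big)^{1/2}.
\end{split}
\]
The sets $B^2_\nu$ have bounded overlap and lie in
$[-\kappa,2\kappa]\times\RR^{2n}$. So \eqref{hb} and Minkowski's inequality
give
\[
\sum_\nu\|h_\nu\|_{L^2}^2\lesssim_K\|F\|_{L^1L^2}^2+\kappa\|\hat U\|_{L^2(\Sigma)}^2 .
\]
By Lemma~\ref{hats} and Proposition~\ref{max} we arrive at
\[
\|\hat v\|_{L^2(\Sigma)}\le\big(CK^{-1}+K^Ce^{-\theta K}+o(1)\big)\|\hat v\|_{L^2(\Sigma)}
+C(K)\|f\|_{L^1L^2}.
\]
We choose first $K$ and then $\kappa$ so that the first term on the right can
be absorbed. Since $\sup_t|v(t,X)|\le\|\hat v(X,\cdot)\|_{\ell^2}$, this proves
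\eqref{est}.
\end{proof}

\section{Local solvability}

In this section we prove Theorems~\ref{maint} and~\ref{dc}. Unmarked norms are
$L^2$ norms in all variables. We begin with the source of \eqref{F}.

\begin{lem}
Let $f_0,f_1,\dots$ be real germs at a point, all in a quasianalytic class
$\cQ$. Then there is $N\ge2$ such that $|f_N|\lesssim\sum_{j<N}|f_j|$ near
this point.
\label{noeth}
\end{lem}

\begin{proof}
In the analytic case the ring of germs is Noetherian. So for large $N$ the germ
$f_N$ lies in the ideal generated by the preceding ones. This is all that
Theorem~\ref{maint} requires.

In general, choose $N$ in this way for the formal Taylor series, and discard
the germs which vanish identically. We use the resolution of singularities in
quasianalytic classes of Bierstone and Milman \cite{BM}. It provides a proper
surjective map $\pi$ of class $\cQ$ onto a neighborhood of the point, such that
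near each point upstairs, in suitable coordinates $y$, each $f_j\circ\pi$ with
$j\le N$ is a monomial $y^{\alpha_j}$ times a nonvanishing function.

At a point of the fiber over the given point, the formal relation shows that
$y^{\alpha_N}$ belongs to the ideal of formal series generated by the
$y^{\alpha_j}$, $j<N$. So it is divisible by one of them. The required
inequality therefore holds near the fiber, and we conclude by properness.
\end{proof}

\begin{prop}
Let $a,b$ be real functions in a quasianalytic class near a point
$(0,X_0)\in\RR^{1+2n}$, which satisfy \eqref{psi} there. Then there are
$a_1,b_1\in C_0^\infty$, equal to $a,b$ near $(0,X_0)$, such that
$P_\lambda=D_t+\lambda(a_1+ib_1)^w(t,x,D/\lambda)$ satisfies
\begin{equation}
\|u\|\le Cr\|P_\lambda u\|
\label{micro}
\end{equation}
for all $\lambda\ge1$, all small $r$, and all $u\in\mathcal S$ supported in
$|t|\le r$.
\label{mic}
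\end{prop}

\begin{proof}
Let $a_1$ be a cutoff of $a$, with flow $\chi$. Near $(0,X_0)$ the flow belongs
to the same class as $a$; this is classical in the analytic case, and is proved
in \cite{Ko} in general. Hence $q=b\circ\chi$ is in the class too. We apply
Lemma~\ref{noeth} to the germs $f_j=H_{q_{t_0}}^jq_t$ in the variables
$(t_0,t,X)$. This gives \eqref{F}, with $\gamma=1$, near $(0,0,X_0)$.

Let $0\le\beta(X)\le1$ have small support and equal $1$ near $X_0$. For small
$t$ define $b_1$ by $b_1\circ\chi=\beta q$. Clearly $\beta q$ satisfies
\eqref{psi}. We check that it also satisfies \eqref{F}. Where $\beta=0$ the
field $H_{\beta q_{t_0}}$ vanishes, and there is nothing to prove. In
$\{q_{t_0}=0\}$ its trajectories are those of $\beta H_{q_{t_0}}$, and
\[
\beta H_{q_{t_0}}(\beta^{j+1}f_j)=\beta^{j+2}f_{j+1}+(j+1)(H_{q_{t_0}}\beta)\beta^{j+1}f_j .
\]
Thus on this set the functions $H_{\beta q_{t_0}}^j(\beta q_t)$ and
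$\beta^{j+1}f_j$, $j\le N$, are related by a bounded triangular matrix with
unit diagonal. Since $|\beta^{N+1}f_N|\lesssim\sum_{j<N}|\beta^{j+1}f_j|$, we
obtain \eqref{F}.

Conditions \eqref{psi} and \eqref{F} are invariant under canonical
transformations, so we may refer the flow to the time $-r$. A dilation in $x$
replaces each symbol $\lambda a_1(t,x,\xi/\lambda)$ by
$\lambda a_1(t,\lambda^{-1/2}X)$. After this, \eqref{sym} and \eqref{F} hold
with a constant $\gamma\geq1$, uniformly in $\lambda$ and $r$.
Theorem~\ref{evol} on the interval $[-r,r]$ gives
$\|u\|_{L^\infty L^2}\lesssim\|P_\lambda u\|_{L^1L^2}$, and \eqref{micro}
follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{maint}]
We may assume that the point is $0$ and that $P$ has a compactly supported
kernel. By the Hahn--Banach theorem it suffices to prove that
\begin{equation}
\|v\|_{H^{-s}}\lesssim\|P^*v\|_{H^{1-m-s}}
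\label{dual}
\end{equation}
for test functions $v$ supported near $0$. The operator
$Q=\langle D\rangle^{1-m-s}P^*\langle D\rangle^s$ has order one and principal
symbol $\bar p|\zeta|^{1-m}$. We claim that
\begin{equation}
\|u\|\le Cr(\|Qu\|+\|u\|)+C_r\|u\|_{H^{-1}}
\label{qest}
\end{equation}
for small $r$ and test functions $u$ supported in $|z|\le r$.

Let $1\le|\zeta_0|\le2$ and suppose first that $p(0,\zeta_0)=0$. By Euler's
identity $\zeta_0\cdot\p_\zeta p=0$ there. So there are orthonormal coordinates
$z=(t,x)$, $\zeta=(\tau,\xi)$, in which $\tau_0=0$ and
$\p_\tau p(0,\zeta_0)\ne0$. By the Weierstrass preparation theorem,
\[
\bar p|\zeta|^{1-m}=e\cdot(\tau+a(t,x,\xi)+ib(t,x,\xi))
\]
near $(0,\zeta_0)$. Here $e\ne0$, the functions $a,b$ are real, and all three
are analytic and homogeneous. Condition $(\Psi)$ for $p$ implies \eqref{psi}.
Let $P_\lambda$ be as in Proposition~\ref{mic}.

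Let $\psi(\zeta)$ be supported close to $\zeta_0$, let $\tilde\psi\in
C_0^\infty(\RR^d\setminus0)$ equal $1$ near its support, and write
$\psi_\lambda=\psi(D/\lambda)$. For $u$ supported in a fixed small ball about
$0$, the symbolic calculus gives
\[
\|P_\lambda\psi_\lambda u\|\lesssim\|\psi_\lambda Qu\|+\|\tilde\psi_\lambda u\|+\lambda^{-1}\|u\| .
\]
If $u$ is supported in $|z|\le r$, then $\psi_\lambda u$ is
$O_r(\lambda^{-\infty})\|u\|_{H^{-1}}$ in $L^2(|t|\ge2r)$. We cut it off there
and apply \eqref{micro}, to get
\[
\|\psi_\lambda u\|\le Cr\big(\|\psi_\lambda Qu\|+\|\tilde\psi_\lambda u\|+\lambda^{-1}\|u\|\big)
+C_r\lambda^{-1}\|u\|_{H^{-1}} .
\]
If $p(0,\zeta_0)\ne0$, the same bound holds by ellipticity for $\lambda\ge1/r$,
and trivially for smaller $\lambda$. We choose finitely many $\psi$ with
$\sum|\psi|^2\ge1$ on $1\le|\zeta|\le2$, and sum the squares over dyadic
$\lambda$. This proves \eqref{qest}.

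Now fix $r$ with $Cr\le1/2$. For $v$ supported in $|z|\le r/2$, we apply
\eqref{qest} to a cutoff of $\langle D\rangle^{-s}v$. By pseudolocality this
gives \eqref{dual} with the additional term $\|v\|_{H^{-s-1}}$ on the right.

Suppose that \eqref{dual} fails in every neighborhood of $0$. Then there are
$v_j$ of norm one in $H^{-s}$, with supports shrinking to $0$, such that
$P^*v_j\to0$ in $H^{1-m-s}$. A subsequence converges in $H^{-s-1}$ to some $v$,
and $v\ne0$ by the estimate just proved. This $v$ is supported at $0$, so its
wave front set is the whole fiber over $0$. Since $P^*v=0$, it follows that
$p(0,\cdot)=0$. This is impossible for an operator of principal type.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dc}]
Let $P$ be the operator in \eqref{l2}. Suppose first that $\cQ$ is
quasianalytic. We argue as for \eqref{qest}, with multipliers
$\psi(D_x/\lambda)$. These preserve the support in $t$, so \eqref{micro}
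applies directly. For the low frequency part $u_0$ of $u$ we use
$\|u_0\|\le2r\|D_tu_0\|\le Cr(\|Pu\|+\|u\|)$. Altogether
$\|u\|\le Cr(\|Pu\|+\|u\|)$, which gives \eqref{l2}.

Suppose now that $\cQ$ is not quasianalytic. We follow the idea of \cite{L2}.
For functions of one variable let
$\|f\|_M=\sup_k\|f^{(k)}\|_{L^\infty}/(k!M_k)$. Every interval contains the
support of a nonzero function $f\ge0$ with $\|f\|_M<\infty$
\cite[Section 1.3]{H}. Let $E_k=(2^{-k-1},2^{-k})$. We take $a=0$ and
\[
b=\alpha(|t|)\big(\xi_1+1_{t>0}V(x_1)|\xi|\big),\qquad
\alpha=\sum\alpha_k,\quad V=\sum V_k ,
\]
where $\alpha_k,V_k\in C_0^\infty(E_k)$ are nonnegative and
$\|\alpha_k\|_M+\|V_k\|_M\le2^{-k}$. Then $b$ belongs to $\cQ$ and satisfies
\eqref{psi}.

Let $P_k$ be the operator obtained by stopping both sums at $k$. Given the
earlier terms, we shall find arbitrarily small $\alpha_k$, $V_k$ and a test
function $u_k$, supported in $[-2^{-k},2^{-k}]^{1+n}$, with
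$\|P_ku_k\|<\|u_k\|/k$. If the later terms are small enough, then
$\|Pu_k\|<2\|u_k\|/k$, and \eqref{l2} fails.

Fix a small $\alpha_k\ne0$ and a nonzero $\varphi\in C_0^\infty(E_k)$, and let
$S(t)=\int_0^{|t|}\alpha_k$. Let $\beta(t)$ be a cutoff in $(-2^{-k},2^{-k})$
which equals $1$ on an interval containing the support of $\alpha_k(|t|)$. Let
$\varrho(t)$ increase smoothly from $0$ for $t\le0$ to $1$ for
$t\ge2^{-k-1}$. For $\mu>0$ and a real function $\Phi(x_1)$ put
\[
w=\beta e^{-\mu S}\varphi(x_1)\big((1-\varrho)e^{i\mu x_1}+\varrho\,e^{-i\mu x_1-i\Phi}\big).
\]
Then $|w|=|\varphi|$ for $-2^{-k-1}\le t\le0$, and
\[
\big|(\p_t-\alpha_k(|t|)(D_1+1_{t>0}\Phi'))w\big|
\le e^{-\mu S}\big(|\beta'\varphi|+\alpha_k(|t|)|\varphi'|\big)
+|\varrho'\varphi|\,|e^{-i\Phi}-e^{2i\mu x_1}| .
\]
The first term tends to zero in $L^2$ as $\mu\to\infty$, by dominated
convergence. Fix $\mu$ large.

To make the second term small, approximate $e^{2i\mu x_1}$ in $L^2(E_k)$ by
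$e^{-i\Phi_0}$, where $\Phi_0$ is a step function with jumps in $E_k$. By
adding multiples of $2\pi$ we can make $\Phi_0$ increasing. Let $\Phi$ be a
close mollification of $\Phi_0$, with $0\le\Phi'\in C_0^\infty(E_k)$ and
$\|\Phi'\|_M<\infty$.

Finally let $V_k=\Phi'/\Lambda$ and
$u_k=w\,\psi(x_2,\dots,x_n)e^{i\Lambda x_2}$, where $\psi\neq0$ is a test
function with small support. As $\Lambda\to\infty$ we have
$(|D_x|-D_2)u_k\to0$ in $L^2$. Since the $E_j$ are disjoint, it follows that
$\sum_{j\le k}V_j|D_x|u_k-\Phi'u_k\to0$. So for large $\Lambda$ the function
$V_k$ is as small as we wish, and $\|P_ku_k\|<\|u_k\|/k$.
\end{proof}

\end{document}
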